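# Measure Zero for the Boundaries of Bers Slices and of Deformation Spaces of Kleinian Groups

Claude

*Autonomous unpublished manuscript*

Let $G\subset PSL(2,\mathbf C)$ be a convex cocompact Kleinian group. Its quasiconformal deformation space $\mathcal T(G)$ is an open subset of the character variety of $G$, and every point of $\partial\mathcal T(G)$ is again discrete and faithful. Keen, Maskit and Series [KMS] studied the most special of these boundary points, the maximally parabolic groups. They proved that these are geometrically finite and, in the case of pinched function groups, determined by their parabolic elements. Such groups are dense in the Bers boundary [Mc1], and the ending lamination theorem [BCM] now classifies all boundary points.

The classification does not say how large the boundary is. The groups with parabolics lie on countably many hypersurfaces, so the issue is the degenerate groups, which form a residual subset of the Bers boundary [Be]. Whether they have positive measure is the parameter space counterpart of the Ahlfors measure problem. No general principle of conformal dynamics decides it, since there are quadratic Julia sets of positive area [BC]. We prove the following.

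**Theorem I.** *Let $X$ be any closed Riemann surface of genus $g\ge2$. The boundary of the Bers embedding of Teichmüller space in the space $Q(X)\cong\mathbf C^{3g-3}$ of quadratic differentials has Lebesgue measure zero.*

**Theorem II.** *Let $G$ be a non-elementary, torsion free, convex cocompact Kleinian group with non-empty regular set. Assume that $G$ is not a free product, and is not the fundamental group of a closed non-orientable surface. Then $\partial\mathcal T(G)$ has measure zero in the character variety. In particular, the boundary of quasifuchsian space has measure zero in every genus.*

Both rest on a statement about arbitrary holomorphic families. Its terms are defined in section 1.

**Theorem III.** *In a holomorphic family of representations of a closed orientable surface group, consider the parameters at which the representation is singly degenerate and the family is transverse to its quasiconformal deformations. These form a set of measure zero.*

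We know of no earlier proof of these statements. One consequence concerns Goldman's conjecture on the ergodicity of the mapping class group outside quasifuchsian space: it makes no difference whether one removes that space or its closure. We do not treat free products, and hence Schottky space, nor non-orientable surface groups, nor spaces with persistent cusps.

There are two methods. The first applies when the manifold returns often enough to a compact set of geometries. We change the marking and rescale the parameter about a point of density. In the limit we obtain a non-constant entire family of discrete groups, which is impossible. The rescaling follows Zalcman's principle, and the scales are selected as in Pliss's lemma. The expansion that drives it is a linear form of McMullen's inflexibility [Mc2]; see also Kapovich [Ka].

A singly degenerate group with arbitrarily short geodesics need have no such recurrence. For these groups we use the cone manifolds of angle $4\pi$ that Bromberg [Br3] introduced to attack the density conjecture, and their deformation theory, due to Bromberg and to Brock and Bromberg [Br1, Br2, BB]. The new point is that such a cone manifold is determined, up to 16 choices, by its holonomy and one pants decomposition. Consequently, over a bounded region of Teichmüller space, all these cone manifolds together have finite symplectic volume. The mean value inequality transfers this bound to each transversal, and the Borel–Cantelli lemma finishes the proof.

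Section 1 fixes notation and collects background. Section 2 contains the rescaling argument, and section 3 applies it to doubly degenerate groups. Section 4 constructs families of cone manifolds, and section 5 bounds their volume. The three theorems are proved in section 6.

## 1. Preliminaries

**1.1. Basics.** Throughout, $S$ is a closed oriented surface of genus $g\ge2$, $\Gamma=\pi_1(S)$, $m=3g-3$, and $\mathrm{Teich}$ is Teichmüller space. *Null* means of Lebesgue measure zero in local coordinates. In inequalities, $C$ is a constant which may change from line to line.

Let $AH$ be the closed set of discrete faithful characters of $\Gamma$ in $PSL(2,\mathbf C)$. Let $\mathcal X\subset\mathbf C^d$ be the irreducible component of the character variety that contains it. Points of $AH$ are smooth, with tangent space $H^1(\Gamma,sl_2\mathbf C)$ of dimension $2m$. Let $\mathrm{Mod}$ be the mapping class group modulo the kernel of its action on $\mathcal X$. Its elements act by restrictions of polynomial maps of $\mathbf C^d$. They preserve Goldman's holomorphic symplectic form and the associated volume, which we denote by $\mathrm{vol}$.

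If $\rho\in AH$ has no parabolics, then $N_\rho=\mathbf H^3/\rho(\Gamma)$ is homeomorphic to $S\times\mathbf R$, and each end is convex cocompact or degenerate [Th, Bo]. We use the terms *singly* and *doubly degenerate* only for groups without parabolics. In the singly degenerate case we assume, by symmetry, that the lower end is convex cocompact.

Projective structures on $S$ form a holomorphic bundle over $\mathrm{Teich}$, and holonomy is a local biholomorphism from this bundle to $\mathcal X$; see [Du]. The distance between two structures in one fibre is the hyperbolic sup norm of their Schwarzian. We write $\|\Sigma\|$ for the distance from $\Sigma$ to the Fuchsian structure. By Nehari's theorem, $\|\Sigma\|\le3/2$ when the developing map is injective.

The quasiconformal deformations of a singly degenerate $\rho$ are parametrised by the conformal structure at the lower end [Su1]. Their lower projective structures therefore form a holomorphic section of the bundle, which we call the *leaf* of $\rho$. Let $V_\rho\subset T_\rho\mathcal X$ be its tangent space, which has dimension $m$. A holomorphic map $\Psi:U\to\mathcal X$ from a complex manifold is *transverse* at $t$ if $\rho=\Psi(t)$ is singly degenerate and
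$$d\Psi(T_tU)+V_\rho=T_\rho\mathcal X.$$
We shall also use the fact that a holomorphic family of discrete faithful representations over a ball consists of quasiconformal deformations of one group [Su2].

**1.2. Fenchel–Nielsen coordinates.** Let $P$ be a pants decomposition. Each $\alpha\in P$ has a complex length $L_\alpha$, with $\mathrm{Re}\,L_\alpha\ge0$, and a complex twist $\tau_\alpha$, both defined modulo $2\pi i$. To define $\tau_\alpha$, fix on each side of a lift of $\alpha$ another boundary line of the adjacent lifted pair of pants. Take the complex distance, along the axis of $\alpha$, between the common perpendiculars to the two corresponding axes.

Off a null set, $(L,\tau)$ determines the character up to a bounded number of choices. The twist flows are the Hamiltonian flows of the lengths [Go], so $\mathrm{vol}$ is a constant multiple of Lebesgue measure in $(L,\tau)$. The Dehn twist in $\alpha$ adds $L_\alpha$ to $\tau_\alpha$. As in Wolpert's proof that moduli space has finite volume, we conclude:

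(1.1) *For every constant $\lambda$, the set where $\mathrm{Re}\,L_\alpha\le\lambda$ for all $\alpha\in P$ has finite volume modulo the Dehn twists in $P$.*

**1.3. Sweepouts.** Fix constants $a$ and $A$, depending only on $S$, with the following properties for every hyperbolic metric on $S$ [Bu]. Through each point there passes an essential simple loop of length at most $a$. Each simple closed geodesic of length at most $a$ belongs to a pants decomposition whose curves have length less than $A$.

A *$K$-surface* in a marked manifold is a map of $S$, in the homotopy class of the marking, which is $K$-Lipschitz for some hyperbolic metric $\sigma$ on $S$.

**Theorem 1.1 (Thurston [Th], Canary [Ca]).**

*(a) There is $K=K(S)$ such that each doubly degenerate manifold has a homotopy $F_s$, $s\in\mathbf R$, of $K$-surfaces which leaves through the lower end as $s\to-\infty$ and the upper end as $s\to+\infty$. The metrics $\sigma_s$ vary continuously in $\mathrm{Teich}$.*

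*(b) For $r\ge1$ there is $K=K(S,r)$ such that, in each quasifuchsian manifold, a homotopy of $K$-surfaces joins the two boundary components of the $r$-neighbourhood of the convex core.*

This is the usual interpolation by pleated or simplicial hyperbolic surfaces. Outside the convex core, in (b), one uses the equidistant surfaces, which are uniformly Lipschitz images of the conformal boundary [EM].

**1.4. Infinitesimal deformations.** Let $N=\mathbf H^3/G$ and let $E$ be the flat bundle of Killing fields, with its usual metric. Then $H^1(G,sl_2\mathbf C)=H^1(N,E)$. Call a class *quasiconformal* if it is the coboundary of a continuous vector field $V$ on the sphere with $\bar\partial V\in L^\infty$. The next two lemmas are standard, and we include the short proofs.

**Lemma 1.2.** *A class is quasiconformal if and only if it is represented by a bounded closed $E$-valued form on $N$.*

**Proof.** Given $V$, let $\kappa(p)$ be its orthogonal projection to $sl_2\mathbf C$, in the visual $L^2$ norm at $p\in\mathbf H^3$. Then $d\kappa$ is invariant and represents the class. It is unchanged when an element of $sl_2\mathbf C$ is added to $V$. Since the visual norm of $V-\kappa(p)$ at $p$ is at most $C\|\bar\partial V\|_\infty$, the form $d\kappa$ is bounded.

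Conversely, lift a bounded form to the upper half space and write it as $d\kappa$. Regard $\kappa(z,h)$ as a quadratic polynomial vector field. Integrating $d\kappa$ shows that $V(z)=\lim_{h\to0}\kappa(z,h)(z)$ exists, and that
$$|V(w)-\kappa(z,h)(w)|\le Ch\qquad\text{for }|w-z|\le h.$$
Mollifying at scale $h$ and letting $h\to0$ gives $|\bar\partial V|\le C$. The same holds in a chart at infinity, and $V$ has the same coboundary as $\kappa$. ∎

**Lemma 1.3.** *Every compactly supported $E$-valued 1-form $\alpha$ on $N$ can be written as $d\beta+\eta$, with $\|\eta\|_{2}\le C\|d\alpha\|_{2}$ and $C$ universal.*

**Proof.** By the formula of Matsushima and Murakami and the positivity theorem of Raghunathan [MM, Ra], the Laplacian on $E$-valued 1-forms and 2-forms is bounded below by a universal positive constant. As $N$ is complete, we can solve $\Delta\xi=\alpha$ in $L^2$. Put $\beta=\delta\xi$ and $\eta=\delta d\xi$. Then
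$$\|\eta\|^2=\langle d\alpha,d\xi\rangle\le\|d\alpha\|\,\|d\xi\|\le C\|d\alpha\|\,\|\eta\|.\qquad∎$$

## 2. Rescaling at a point of density

Let $\rho\in AH$ have no parabolics. For $g\in\mathrm{Mod}$, the manifold $N_{g\rho}$ is $N_\rho$ with a new marking. A *$b$-block* for $g$ is a $b$-bilipschitz embedding of $S\times[0,1]$, with a fixed product metric, which induces this new marking. A *chain* is a sequence of disjoint $b$-blocks $B_0,B_1,\dots$, for elements $g_0,g_1,\dots$, each lying above its predecessor.

For a chain, the characters $g_n\rho$ lie in a compact subset of $AH$. For $v\in T_\rho\mathcal X$, let $|v|_n$ be the Euclidean length of $dg_n(v)$.

**Lemma 2.1.** *For each $v$, either $|v|_n\to0$, or there is $\chi>0$ such that $|v|_n\ge e^{\chi n}$ for all large $n$. The vectors of the first kind form a subspace of dimension at most $m$.*

**Proof.** The blocks have uniformly bounded geometry. So every closed form representing $v$ on $B_n$ has $L^2$ norm at least $|v|_n/C$, and some such form has norm at most $C|v|_n$.

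Represent $v$ by a form $\omega$ on $N_\rho$ which satisfies this upper bound on both $B_0$ and $B_n$. Let $u$ be a function of bounded gradient, equal to $1$ between these blocks and to $0$ below $B_0$ and above $B_n$. Apply lemma 1.3 to $u\omega$. The resulting form $\eta$ represents $v$ on each intermediate block, so
$$s_n:=\sum_{0<k<n}|v|_k^2\le C\bigl(|v|_0^2+|v|_n^2\bigr).$$

If $s_n$ is bounded, then $|v|_n\to0$. Otherwise $s_n\le2C|v|_n^2$ for large $n$. Then $s_{n+1}\ge(1+1/2C)s_n$, and $|v|_n$ grows exponentially.

The symplectic form is invariant, and bounded on compact sets. Hence the vectors of the first kind form an isotropic subspace. ∎

**Proposition 2.2.** *Let $\Psi$ be a holomorphic map from a neighbourhood of $0\in\mathbf C^k$ to $\mathcal X$. Let $f_n\in\mathrm{Mod}$ and $\Psi_n=f_n\cdots f_1\Psi$, and suppose that the sequence $\rho_n=\Psi_n(0)$ is bounded. Suppose that $f_n$ is $e^{c_n}$-Lipschitz on the ball of radius $e^{-c_n}$ about $\rho_{n-1}$, where $c_n\ge1$. Assume also:*

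*(i) for some $\chi>0$, $\|d\Psi_n(0)\|\ge e^{5\chi n}$ for all large $n$;*

*(ii) for each $\delta>0$ there is a finite set $\mathcal F\subset\mathrm{Mod}$ with*
$$\limsup_{N\to\infty}\frac1N\sum_{n\le N,\ f_n\notin\mathcal F}c_n<\delta .$$

*Then $0$ is not a point of density of $\Psi^{-1}(AH)$.*

**Proof.** Choose $r_0$ so that $\Psi$ is defined near $\{|t|\le r_0\}$ and $|\Psi-\rho_0|\le1$ on this ball. Let $r_n$ be the largest $r\le r_{n-1}$ such that $|\Psi_n(t)-\rho_n|\le1$ for $|t|\le r$. Put $a_n=\log(r_{n-1}/r_n)$. The Schwarz lemma for $\Psi_{n-1}$ gives $0\le a_n\le c_n$. Cauchy's estimate and (i) give $\sum_{n\le N}a_n\ge4\chi N$ for large $N$.

Call $n$ a *record* if $\sum_{i\le n}(a_i-\chi)$ exceeds all the earlier partial sums, including the empty one. At a record,
$$r_{n-j}\ge e^{\chi j}r_n\qquad(1\le j\le n).\tag{2.1}$$
The maximum of the partial sums increases only at records, and then by at most $a_n$. So the sum of $a_n$ over the records $n\le N$ is at least $3\chi N$.

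Choose $\mathcal F_0$ by (ii) with $\delta=\chi$. Since the $\rho_n$ are bounded, the Schwarz lemma gives a constant $A_0$ such that $a_n\le A_0$ whenever $f_n\in\mathcal F_0$. Thus the records with $f_n\in\mathcal F_0$ have lower density at least $2\chi/A_0$. For $j\ge1$, choose $\mathcal F_j$ by (ii) with $\delta=2^{-j}\chi/A_0$. For every $J$ there are then infinitely many records $n$ with $f_{n-j}\in\mathcal F_j$ for $0\le j\le J$. Diagonalising, we obtain a sequence of records along which each $f_{n-j}$ is eventually constant.

Along this sequence put $h_n(t)=\Psi_n(r_nt)$. By (2.1), $\Psi_{n-j}(r_nt)$ is bounded for $|t|\le e^{\chi j}$, and $h_n$ is obtained from it by applying a fixed polynomial map. Hence a subsequence of $h_n$ converges locally uniformly to an entire map $h:\mathbf C^k\to\mathcal X$. Since $r_n<r_{n-1}$, we have $\max_{|t|\le1}|h_n(t)-h_n(0)|=1$. So $h$ is not constant.

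Suppose $0$ is a point of density. Then every $t\in\mathbf C^k$ is a limit of points $t_n$ with $h_n(t_n)\in AH$, so $h$ takes values in $AH$. The squared trace of each non-trivial element is then an entire function omitting $[0,4)$, and is constant. Therefore $h$ is constant, a contradiction. ∎

**Corollary 2.3.** *Suppose that $\Psi$ is transverse at $t$, and that the injectivity radius of $N_{\Psi(t)}$ is bounded below. Then $t$ is not a point of density of $\Psi^{-1}(AH)$.*

**Proof.** Let $\rho=\Psi(t)$. By Minsky's model for ends of bounded geometry ([Mi]; in bilipschitz form, [BCM]), the upper end contains a chain for which the elements $f_n=g_ng_{n-1}^{-1}$ lie in a finite set. So (ii) holds, with $c_n$ constant.

Near $\rho$ on its leaf, the groups are uniformly quasiconformally conjugate to $\rho$. Their images under the $g_n$ are therefore uniformly bounded. By Cauchy's estimate, $|v|_n$ is bounded for $v\in V_\rho$. Lemma 2.1 now shows that $V_\rho$ is exactly the space of vectors of the first kind. By transversality, the image of $d\Psi$ contains a vector of the second kind. This gives (i) for the family $g_0\Psi$. ∎

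## 3. Doubly degenerate groups

**Theorem 3.1.** *The doubly degenerate characters form a null subset of $\mathcal X$.*

Here we shall obtain condition (ii) from the ergodic theorem. We begin with an integrability estimate.

Let $P_1,\dots,P_k$ represent the topological types of pants decompositions, and choose a curve $\alpha_i\in P_i$. Let $\mathcal D_i\subset\mathrm{Teich}$ be the open set where each curve of $P_i$ has length less than $A$, and twist of absolute value less than its length. The translates of the $\mathcal D_i$ form a locally finite cover of $\mathrm{Teich}$, and only finitely many $g$ satisfy $g\mathcal D_i\cap\mathcal D_j\ne\emptyset$ [Bu]. Put
$$\|\rho\|=2+|\rho|,\qquad w_i(\rho)=1+\sum_{\alpha\in P_i}|\log\mathrm{Re}\,L_\alpha|.$$
In this section $K$ is the constant of theorem 1.1(a).

**Lemma 3.2.** *There are Borel sets $\mathcal Y_i\subset\mathcal X$, with $\int_{\mathcal Y_i}\log\|\rho\|\,d\mathrm{vol}<\infty$, which have the following property. If $\rho$ is doubly degenerate and has a $K$-surface with metric $\sigma\in\mathcal D_i$, then $\rho\in\mathcal Y_i$.*

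**Proof.** For such a $\rho$ and $\alpha\in P_i$, we have $\mathrm{Re}\,L_\alpha\le K\ell_\sigma(\alpha)\le KA$. So the collars of $P_i$ in $\sigma$ have width at most $Cw_i$, and fixed generators of $\Gamma$ move some point $p\in\mathbf H^3$ by at most $Cw_i$. Hence $\log\|\rho\|\le Cw_i$.

If a loxodromic of translation length $\ell$ moves $p$ by $d$, its axis passes within $d+|\log\ell|+C$ of $p$. So the three axes that define $\tau_\alpha$ pass within $Cw_i$ of $p$. By discreteness and the bound on the lengths, the projection of each of these axes to another has bounded diameter. Hence $|\mathrm{Re}\,\tau_\alpha|\le Cw_i$.

Define $\mathcal Y_i$ by these three bounds. By section 1.2, the integral is at most a constant times the integral of $w_i^{m+1}$ over a bounded set of complex lengths. This is finite. ∎

**Proof of theorem 3.1.** Suppose there is a compact set $\mathcal K$ of doubly degenerate characters with positive volume. Choose base points $o(\rho)\in N_\rho$ continuously. Algebraic convergence to a surface group without parabolics is strong [Th, Ca]. So the pointed marked manifolds vary continuously over $\mathcal K$ in the geometric topology. By compactness, the following hold uniformly for $\rho\in\mathcal K$, all balls being centred at $o(\rho)$.

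1. There is a $b$-block $B(\rho)$ for the identity marking inside the ball of radius $R_0$. We choose it measurably.
2. There is $R_1>R_0$ with this property: if an essential loop of length at most $KA$ meets the $R_0$-ball, then every freely homotopic loop of length at most $KA$ lies in the $R_1$-ball.
3. There is a finite set $\mathcal F\subset\mathrm{Mod}$ with this property: if a $K$-surface with metric $\sigma$ meets the closed $R_1$-ball, and $g\sigma\in\mathcal D_i$, then $g\in\mathcal F$. Indeed, the bounded diameter lemma confines these surfaces to a fixed ball, and so confines their metrics to a compact subset of $\mathrm{Teich}$.
4. The elements $g$ for which $g\rho\in\mathcal K$, and $o(g\rho)$ is within $3R_1$ of $o(\rho)$, lie in a fixed finite set.

The fixed point set of a non-trivial mapping class is null. We may therefore shrink $\mathcal K$, keeping positive volume, so that only $g=1$ occurs in 4.

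For $\rho\in\mathcal K$, the blocks $B(g\rho)$ with $g\rho\in\mathcal K$ are now disjoint, locally finite and linearly ordered in $N_\rho$. If there is a next block above $B(\rho)$, let $f(\rho)$ be the corresponding element $g$.

Let $\mathcal I(\rho)$ be the set of pairs $(g,i)$ such that $g\rho\in\mathcal Y_i$, and the geodesic of $g^{-1}\alpha_i$ in $N_\rho$ lies above $B(\rho)$ and below the next block, if there is one. A geodesic lies in at most one gap between blocks. Changing variables by each $g$ therefore gives
$$\int_{\mathcal K}\ \sum_{(g,i)\in\mathcal I(\rho)}\log\|g\rho\|\,d\mathrm{vol}\ \le\ \sum_i\int_{\mathcal Y_i}\log\|\rho\|\,d\mathrm{vol}<\infty.\tag{3.1}$$

Take the sweepout $F_s$ of theorem 1.1(a). Suppose that $F_s$ lies in the gap above $B(\rho)$ and misses the $R_1$-balls belonging to the blocks that bound the gap. If $g\sigma_s\in\mathcal D_i$, then $(g,i)\in\mathcal I(\rho)$. This follows from lemma 3.2 and property 2, because the loop $F_s(g^{-1}\alpha_i)$ is homotopic to its geodesic through loops of length at most $KA$.

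If there is no next block, the sweepout supplies infinitely many elements of $\mathcal I(\rho)$. By (3.1), this happens only on a null set. So $T\rho=f(\rho)\rho$ is defined almost everywhere on $\mathcal K$. It is injective and piecewise given by mapping classes, so it preserves the finite measure $\mathrm{vol}|_{\mathcal K}$.

We next write $f(\rho)$ as a word. Let $s_1$ be the first time at which $F_s$ meets the closed $R_1$-ball about $o(T\rho)$. Let $s_0$ be the last time, not later than $s_1$, at which it meets the one about $o(\rho)$. Between these times $F_s$ lies in the gap. Cover the path $\sigma_s$, $s_0\le s\le s_1$, by successive overlapping sets $g^{-1}\mathcal D_i$. By property 3, the first $g$ is in $\mathcal F$ and the last is in $\mathcal Ff(\rho)$.

After erasing repetitions we have a path from $1$ to $f(\rho)$ in $\mathrm{Mod}$. Its steps lie in a fixed finite set, and all but boundedly many of its vertices come from $\mathcal I(\rho)$. Each step is a polynomial map, and so is $\|\rho'\|^C$-Lipschitz on the unit ball about any $\rho'$. Therefore $f(\rho)$ is $e^{c(\rho)}$-Lipschitz on the ball of radius $e^{-c(\rho)}$ about $\rho$, where
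$$c(\rho)=C\Bigl(1+\sum_{(g,i)\in\mathcal I(\rho)}\log\|g\rho\|\Bigr).$$
By (3.1), $c$ is integrable.

Put $f_n=f(T^{n-1}\rho)$ and $c_n=c(T^{n-1}\rho)$. Apply Birkhoff's theorem to $c\cdot1_{\{f\notin\mathcal F'\}}$, for finite sets $\mathcal F'$ exhausting $\mathrm{Mod}$. This gives condition (ii) of proposition 2.2 for almost every $\rho$. The successive blocks form a chain, so lemma 2.1 gives condition (i), with $\Psi$ a chart of $\mathcal X$. Thus almost no point of $\mathcal K$ is a point of density of $AH$. This contradicts Lebesgue's theorem. ∎

## 4. Families of cone manifolds

**4.1. The theorems of Bromberg and Brock.** Let $\gamma$ be an essential simple closed curve on $S$. A *$\gamma$-cone manifold* $M$ is a complete hyperbolic cone metric on $S\times\mathbf R$, with cone angle $4\pi$ along $\gamma\times\{0\}$, and with compact convex core. Write $\ell(M)$ for the length of the singular curve. Call $M$ *$\epsilon$-short* if $\ell(M)<\epsilon$ and the singular curve has an embedded tube of radius greater than $\sinh^{-1}\sqrt2$.

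The universal cover $\tilde M$ is a CAT$(-1)$ space. Since a rotation through $4\pi$ is trivial, there are a holonomy representation of $\Gamma$ and an equivariant developing map $D:\tilde M\to\mathbf H^3$, branched along the singular lines. The two ends carry projective structures $\Sigma_-,\Sigma_+$ with this holonomy. Let $X,Y$ be their conformal structures, and let $N(X,Y)$ be the quasifuchsian manifold with the same conformal boundary.

**Theorem 4.1 (Bromberg [Br3]; see also [BB]).** *Let $\rho$ be singly degenerate, and let $N_\rho$ have a sufficiently short primitive closed geodesic, of length $\ell$. This geodesic is homotopic to a simple curve $\gamma$. There is a $\gamma$-cone manifold $M$, with $\ell(M)=\ell$ and tube radius greater than $\sinh^{-1}\sqrt2$, whose lower projective structure is that of $N_\rho$.*

**Theorem 4.2 ([Br1, Br2, BB]).** *There is $\epsilon_0>0$ such that the following hold for every $\epsilon_0$-short $M$.*

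*(a) The $\gamma$-cone manifolds near $M$ are parametrised homeomorphically by a neighbourhood of $(X,Y)$.*

*(b) There is a homeomorphism $N(X,Y)\to M$, respecting the markings, which takes the Margulis tube of $\gamma$ to a round tube about the singular curve, and is a $2$-bilipschitz diffeomorphism outside these tubes.*

*(c) The lower projective structures of $M$ and $N(X,Y)$ are within $C\ell(M)$ of each other. Here $C$ depends only on an upper bound for $\|\Sigma_-\|$ and a lower bound for the injectivity radius of $X$.*

Part (a) is local rigidity. Parts (b) and (c) are the drilling theorem and the Schwarzian estimate, applied to the deformation of the cone angle from $4\pi$ to $2\pi$.

**Lemma 4.3.** *If $\epsilon$ is small, the following hold for every $\epsilon$-short $M$, with universal constants. We write $N=N(X,Y)$.*

*(a) The length of $\gamma$ in $N$ is comparable to $\ell(M)$, and the tube radius of $M$ tends to infinity as $\epsilon\to0$.*

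*(b) The map in theorem 4.2(b) can be modified inside the tube to a uniformly Lipschitz map $h:N\to M$ which lifts to a uniform quasi-isometry.*

*(c) There is a compact convex set $Z\subset M$, with smooth strictly convex boundary, whose interior contains all the closed geodesics, including the singular curve. Its preimage under $h$ lies in the open $r$-neighbourhood of the convex core of $N$, for a universal $r$.*

**Proof.** (a) Let the tubes in $N$ and $M$ have radii $R,R'$ and core lengths $\ell,\ell'$. Their boundary tori have meridians of lengths $2\pi\sinh R$ and $4\pi\sinh R'$, and areas $\pi\ell\sinh2R$ and $2\pi\ell'\sinh2R'$. The area of the boundary of the Margulis tube is bounded below, so $R'\to\infty$ as $\ell'\to0$. Comparing meridians gives $0\le R-R'\le2$. Comparing areas then gives $\ell\asymp\ell'$.

(b) Extend the map radially, preserving the depth $u$ below the boundary, as far as radius $3$ in $N$. On this region both metrics are uniformly bilipschitz to $du^2+e^{-2u}g_\partial$, where $g_\partial$ is the metric of the boundary torus. So the extension is uniformly bilipschitz.

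There remain two solid tori of bounded diameter. In the universal covers, map one axis to the other by an equivariant affine map. It can be chosen at bounded distance from the map already defined on the boundary cylinder. Interpolate between the two along geodesics. By convexity of the distance function, the result is uniformly Lipschitz. The same construction in the other direction gives a uniformly Lipschitz coarse inverse.

(c) The image under $h$ of the lifted convex core is uniformly quasiconvex. Within a fixed distance of the singular curve, replace the metric by a smooth one of uniformly pinched negative curvature [GT]. In the new metric, the convex hull of this image lies within a uniform distance of it [Bw]. Take a uniform neighbourhood of the hull, large enough to contain the modified region, and smooth its boundary. This boundary is strictly convex and lies where the metric is unchanged. So the set is convex for the cone metric as well, and its quotient is $Z$. The last assertion follows from (b). ∎

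**4.2. Cone leaves.** Let $\mathcal Z$ be the space of pairs $(\Sigma_-,\Sigma_+)$ of oppositely oriented projective structures with the same holonomy. It is a complex manifold, locally biholomorphic to $\mathcal X$ by the holonomy map. We pull $\mathrm{vol}$ back to it. The projection $\pi(\Sigma_-,\Sigma_+)=(X,Y)$ is holomorphic.

Fix a small $\epsilon_1=\epsilon_1(S)$. We require lemma 4.3 to hold, and the tube radius to exceed the constant $20\lambda$ of section 5. Let $\mathcal Z_\gamma\subset\mathcal Z$ be the set of pairs that come from $\epsilon_1$-short $\gamma$-cone manifolds. By theorem 4.2(a) and invariance of domain, $\mathcal Z_\gamma$ is open and $\pi$ is a local biholomorphism on it.

Fix a coordinate ball $B$ with compact closure in $\mathrm{Teich}$. Trivialise the bundle of lower projective structures holomorphically near $\bar B$, and write $\Sigma_-=(X,q)$ with $q\in\mathbf C^m$.

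**Definition 4.4.** A *cone leaf* is a continuous lift of $\bar B\times\{Y\}$ to $\mathcal Z_\gamma$, for some fixed $Y$, along which $\|\Sigma_-\|<2$.

Distinct cone leaves for $\gamma$ are disjoint, and a cone leaf persists when $Y$ is perturbed. So they form a complex $m$-manifold $\mathcal A_\gamma$, with $Y$ as local coordinate. Over $B$ they fill an open set $\mathcal W_\gamma\cong B\times\mathcal A_\gamma$ of $\mathcal Z_\gamma$. We write $q_\gamma(X,y)$ for the holomorphic function $q$ on this set.

**Proposition 4.5.** *Let $M$ be $\epsilon$-short, with $X\in B$ and $\|\Sigma_-\|\le3/2$. If $\epsilon$ is small enough in terms of $B$, then $M$ lies on a cone leaf. At every $X'\in\bar B$, the lower projective structure on this leaf is within $C_B\,\ell(M)$ of that of $N(X',Y)$.*

**Proof.** Since $\bar B$ is simply connected, it suffices to lift each path $(X_s,Y)$ that starts at $(X,Y)$. Suppose the lift exists for $s<s_*$, and represent it by cone manifolds $M_s$.

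The manifolds $N(X_s,Y)$ are uniformly quasiconformal deformations of $N(X,Y)$. So lemma 4.3(a) gives $\ell(M_s)\le C_B\ell(M)<\epsilon_1/2$. As long as $\|\Sigma_-\|\le2$, theorem 4.2(c) gives the stated estimate. With Nehari's theorem, this yields $\|\Sigma_-\|\le7/4$. By continuity, both bounds hold for all $s<s_*$.

As $s\to s_*$, the lengths $\ell(M_s)$ are bounded below, by lemma 4.3(a), and the tubes remain large. So a sequence of the $M_s$, based on the singular curve, converges geometrically to a complete cone manifold $M_*$. The maps of lemma 4.3(b) converge as well, and identify $M_*$ as a marked cone structure on $S\times\mathbf R$, singular along $\gamma$. The sets $Z$ of lemma 4.3(c) have bounded diameter and converge to a compact convex set.

Thus $M_*$ is an $\epsilon_1$-short $\gamma$-cone manifold. The projective structures are determined by neighbourhoods of the convex sets, and so converge to those of $M_*$. The lift therefore has an accumulation point in $\mathcal Z_\gamma$. As $\pi$ is a local homeomorphism there, the lift continues. ∎

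## 5. Counting cone manifolds

The aim of this section is the following bound.

**Theorem 5.1.** $\displaystyle\sum_\gamma\mathrm{vol}(\mathcal W_\gamma)<\infty$, *where $\gamma$ runs over all isotopy classes of essential simple closed curves.*

**5.1. Adapted pants decompositions.** Let $P$ be a pants decomposition containing $\gamma$. Say that $M$ is *adapted* to $P$ if there are a convex set $Z$ as in the first sentence of lemma 4.3(c), and a homotopy $f_s:S\to M$, $0\le s\le1$, in the class of the marking, such that:

- each $f_s$ has Lipschitz constant less than $K_1$ for some hyperbolic metric $\sigma_s$;
- $f_0$ and $f_1$ miss $Z$, and the homotopy has degree $\pm1$ over $Z$;
- for some $s_0$, all the curves of $P$ have $\sigma_{s_0}$-length less than $A$.

This is an open condition on $M$.

For a suitable $K_1=K_1(S)$, every $\epsilon_1$-short $M$ is adapted to some $P$. To see this, compose $h$ with the sweepout of $N(X,Y)$ in theorem 1.1(b). One surface of that sweepout meets the geodesic $\gamma$. Through the point of intersection passes an essential simple loop of length at most $a$. Its image stays in the Margulis tube, so the loop is homotopic to $\gamma$. Now extend $\gamma$ to a pants decomposition as in section 1.3.

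Cutting each pair of pants of $P$ along its theta-shaped spine divides $S$ into annuli, one about each curve of $P$. The universal cover $\tilde S$ is divided into strips $A_g$, where $g$ generates the stabiliser of $A_g$. Call $g$ and $k$ *adjacent* if their strips are distinct and meet. This relation depends only on $P$, and adjacent elements do not commute. Modulo $\langle\gamma\rangle$, exactly four strips are adjacent to $A_\gamma$.

For the metric $\sigma_{s_0}$, the spines can be placed so that $g$ moves each point of $A_g$ by at most a constant $A'(S)$. Fix $\lambda\ge K_1\max(a,A',1)$.

For $g\ne1$ in $\Gamma$, define the convex set
$$T_g=\{p\in\tilde M:\ d(p,gp)\le\lambda\}.$$
Let $T_g^0\subset\mathbf H^3$ be the corresponding set for $\rho(g)$, where $\rho$ is the holonomy. The lift of $f_{s_0}$ takes $A_g$ into $T_g$. Hence $T_g\cap T_k\ne\emptyset$ whenever $g$ and $k$ are adjacent. Call $g$ *singular* if it preserves a singular line, that is, if it is conjugate to a power of $\gamma$.

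**Lemma 5.2.** *Assume in each case that the set in question is non-empty.*

*(a) If $g$ is not singular, $D$ maps $T_g$ and its $\lambda$-neighbourhood isometrically onto $T_g^0$ and its $\lambda$-neighbourhood.*

*(b) If $g$ and $k$ do not commute, the same holds for $T_g\cap T_k$ and $T_g^0\cap T_k^0$. The set $T_g\cap T_k$ is at distance at least $10\lambda$ from all singular lines.*

*(c) If $g$ is singular, $T_g$ and its $\lambda$-neighbourhood are round tubes about its axis. On them $D$ is the double branched cover of a round tube in $\mathbf H^3$.*

**Proof.** Distinct singular lines are more than $40\lambda$ apart. So if a point of $T_g$ is within $10\lambda$ of a singular line, then $g$ preserves that line.

In cases (a) and (b), the open $10\lambda$-neighbourhood of the set is therefore convex and non-singular. So $D$ embeds it isometrically, and preserves the relevant displacement functions near the set. The image of the set is then open and closed in the connected set $T_g^0$, respectively $T_g^0\cap T_k^0$.

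In case (c), this neighbourhood is convex and meets only one singular line. The normal exponential map identifies it with a subset of the model space of cone angle $4\pi$. There the displacement of $g$ is an increasing function of the distance to the axis. ∎

**5.2. The holonomy almost determines the manifold.**

**Proposition 5.3.** *Fix $\gamma$, $P$ and a representation $\rho$. At most 16 points of $\mathcal Z_\gamma$ with holonomy $\rho$ come from $\epsilon_1$-short cone manifolds adapted to $P$.*

**Proof.** We sort these manifolds into 16 types, and show that two of the same type have the same projective structures.

*The types.* By lemma 5.2(b), the tube $T_\gamma$ has radius at least $10\lambda$. So $D$ preserves the displacement of $\gamma$ along its boundary, and $D:T_\gamma\to T_\gamma^0$ is onto. Choose an identification of $T_\gamma$ with a fixed double branched cover of $T_\gamma^0$. On this cover $\gamma$ acts as the unique lift of $\rho(\gamma)$ that moves boundary points by $\lambda$.

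For each of four representatives $k$ adjacent to $\gamma$, the set $T_\gamma\cap T_k$ is one of the two lifts of $T_\gamma^0\cap T_k^0$. These four choices are the *type* of $M$.

Let $M$ and $M'$ have the same type; we use primes for objects belonging to $M'$. Let $W$ be the space of germs of isometries $\varphi$ from $\tilde M$ to $\tilde M'$ satisfying $D'\varphi=D$. By unique continuation $W$ is Hausdorff. The projection $W\to\tilde M$ is a local homeomorphism, and $\Gamma$ acts on $W$ by conjugation.

*One surface lifts to $W$.* For each strip $A_g$ we define an isometry $\varphi_g$ from a neighbourhood of $T_g$ to a neighbourhood of $T'_g$. If $g$ is not singular, take $D'^{-1}D$, using lemma 5.2(a). For $g=\gamma$, use the chosen identifications; the resulting map commutes with $\gamma$. Extend to the conjugates of $\gamma$ equivariantly.

Let $g$ and $k$ be adjacent. Both $\varphi_g$ and $\varphi_k$ carry $T_g\cap T_k$ to $T'_g\cap T'_k$. For a non-singular element this follows from lemma 5.2, and for a singular one from the equality of types. Since $D'$ is injective near $T'_g\cap T'_k$, the two maps agree near $T_g\cap T_k$. The germs of the $\varphi_g$ therefore define an equivariant lift to $W$ of the map $\tilde f_{s_0}:\tilde S\to\tilde M$.

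*The whole homotopy lifts.* Call a germ $\varphi$ at $p$ *anchored* if $p\in T_g$ and $\varphi(p)\in T'_g$ for some $g\ne1$. Only finitely many $T_g$ meet a given compact set. By lemma 5.2, the germs anchored by $g$ are germs of at most two isometries, each defined on a neighbourhood of a closed tube. So the anchored germs over a compact subset of $\tilde M$ form a compact set.

Suppose $\tilde f_s$ has an equivariant lift. Every $x\in\tilde S$ is joined to some translate $gx\ne x$ by a path of $\sigma_s$-length at most $a$. The lift of this path projects to paths of equal length, at most $\lambda$, in $\tilde M$ and $\tilde M'$. Each joins its initial point to the translate of that point by $g$. Hence every value of the lift is anchored.

The lift continues for a short time, because $S$ is compact and $W\to\tilde M$ is a local homeomorphism. It continues to any limiting time, because it stays in a compact subset of the Hausdorff space $W/\Gamma$. So the homotopy lifts to a map $\hat f:S\times[0,1]\to W/\Gamma$.

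*The convex sets are isometric.* Let $O$ be the interior of $Z$. The homotopy has degree $\pm1$ over $O$. So $\hat f$ has non-zero degree over some component of the part of $W/\Gamma$ above $O$. That component is contained in the compact image of $\hat f$. It is therefore proper over $O$, and is a finite covering.

The preimage $\tilde O\subset\tilde M$ is convex, hence simply connected. We thus obtain a local isometry $\varphi:\tilde O\to\tilde M'$, with $D'\varphi=D$, which commutes with a subgroup of finite index in $\Gamma$. Local geodesics in a CAT$(-1)$ space are geodesics, so $\varphi$ is an isometric embedding with convex image.

In fact $\varphi$ commutes with every $g\in\Gamma$. Take $\alpha\in P$ different from $\gamma$. Both $\varphi$ and $g\varphi g^{-1}$ commute with a power of $\alpha$, so both send its axis in $\tilde M$ to its axis in $\tilde M'$. By lemma 5.2(a), $D'$ is injective near that axis. So the two maps agree near the axis, and hence everywhere.

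Thus $\varphi$ induces an isometry, respecting markings and orientations, from $O$ to a convex open subset of $M'$ containing the singular curve. Outside a slightly smaller convex set, each manifold is recovered by the normal exponential map. So $M$ and $M'$ have the same projective structures. ∎

**Proof of theorem 5.1.** Choose representatives $(P_i,\gamma_i)$ for the finitely many topological types of pairs $\gamma\in P$. The holonomy of a manifold adapted to $P_i$ satisfies $\mathrm{Re}\,L_\alpha\le\lambda$ for all $\alpha\in P_i$. By (1.1), the Dehn twists in $P_i$ have a fundamental set $\mathcal H_i$ of finite volume for this region.

Let $\mathcal V_i\subset\mathcal Z_{\gamma_i}$ consist of the points that come from manifolds adapted to $P_i$ and have holonomy in $\mathcal H_i$. By proposition 5.3,
$$\mathrm{vol}(\mathcal V_i)\le16\,\mathrm{vol}(\mathcal H_i).$$

Almost every point of $\mathcal W_\gamma$ is carried into some $\mathcal V_i$ by a mapping class $g$ with $g\gamma=\gamma_i$. Its image has $X\in gB$. The pair $(g,i)$ determines $\gamma$, so
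$$\sum_\gamma\mathrm{vol}(\mathcal W_\gamma)\le\sum_i\sum_{g\in\mathrm{Mod}}\mathrm{vol}\{z\in\mathcal V_i:X(z)\in gB\}\le n_B\sum_i\mathrm{vol}(\mathcal V_i).$$
Here $n_B$ is the number of $g$ with $gB\cap B\ne\emptyset$, which is finite. ∎

## 6. Proofs of theorems I, II and III

**Proof of theorem III.** Let $\Psi:U\to\mathcal X$ be holomorphic. By corollary 2.3 and Lebesgue's theorem, the transverse parameters with injectivity radius bounded below form a null set. Let $\mathcal E$ be the set of the remaining transverse parameters. Each of them has arbitrarily short closed geodesics.

Replace $U$ by the manifold of pairs $(t,\Sigma)$, where $\Sigma$ is a lower projective structure with holonomy $\Psi(t)$. This manifold is second countable and locally biholomorphic to $U$. Lift each point of $\mathcal E$ by using the actual structure at its lower end. It suffices to show that $\mathcal E$ is null near each of its points $t_0$.

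Choose $B$ centred at $X(t_0)$, and write the family as $t\mapsto(X(t),q(t))$. Let $q=q_0(X)$ be the leaf through $t_0$. Transversality says that $q(t)-q_0(X(t))$ is a submersion at $t_0$. Choose coordinates $t=(t',t'')$, with $t'\in\mathbf C^m$, in which its $t'$-derivative is invertible.

Let $t\in\mathcal E$ be near $t_0$, and let $\gamma$ be sufficiently short in $N_{\Psi(t)}$. By theorem 4.1 and proposition 4.5, there is $y\in\mathcal A_\gamma$ with
$$q(t)=q_\gamma(X(t),y).\tag{6.1}$$

We claim that these functions $q_\gamma(\cdot,y)$ tend to $q_0$, locally uniformly on $B$, as $t\to t_0$ and the length of $\gamma$ tends to zero. They form a normal family. By the estimate in proposition 4.5, any limit is a limit of sections with quasifuchsian holonomy. So it is a holomorphic section with discrete faithful holonomy, passing through $(X(t_0),q(t_0))$. By section 1.1 it consists of quasiconformal deformations of $\Psi(t_0)$. As holonomy is locally injective, it agrees with $q_0$ near $X(t_0)$, and hence on $B$. This proves the claim.

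Call $y\in\mathcal A_\gamma$ *good* if $|q_\gamma(\cdot,y)-q_0|<\eta$ on the closed concentric ball of half the radius. Choose $\eta$ small, and then a small product of balls $U'\times U''$ about $t_0$. For every good $y$, the matrix
$$\frac{\partial}{\partial t'}\bigl(q(t)-q_\gamma(X(t),y)\bigr)$$
is then close to one fixed invertible matrix throughout $U'\times U''$.

Let $\mathcal E_\gamma$ be the set of $t\in U'\times U''$ that satisfy (6.1) for some good $y$. By the claim, after shrinking the balls, each point of $\mathcal E\cap(U'\times U'')$ belongs to $\mathcal E_\gamma$ for infinitely many $\gamma$.

Fix $t''$. For each good $y$, equation (6.1) has at most one solution $t'=t'(y)$, and this solution depends holomorphically on $y$. Put $J=\det(\partial q_\gamma/\partial y)$, in local coordinates on $\mathcal A_\gamma$. Differentiate (6.1), and then apply the mean value inequality to the holomorphic function $J(\cdot,y)$:
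$$\Bigl|\det\frac{\partial t'}{\partial y}\Bigr|^2\le C\,|J(X(t),y)|^2\le C\int_B|J(X,y)|^2\,dX .$$
The constants do not depend on $\gamma$. On the compact set where $X\in\bar B$ and $\|\Sigma_-\|\le2$, the symplectic volume is comparable to Lebesgue measure in $(X,q)$. Integrating over $y$ and $t''$, we obtain
$$\mathrm{Leb}(\mathcal E_\gamma)\le C\int_{\mathcal A_\gamma}\int_B|J|^2\,dX\,dy\le C\,\mathrm{vol}(\mathcal W_\gamma).$$
By theorem 5.1 these numbers have a finite sum. The Borel–Cantelli lemma shows that $\mathcal E\cap(U'\times U'')$ is null. ∎

**Proof of theorem I.** Identify $Q(X)$ with the fibre over $X$ of the bundle of projective structures, and let $\Psi$ be the holonomy map. The points at which some non-trivial element has squared trace $4$ lie on countably many proper analytic subsets. Every other boundary point of the Bers embedding is singly degenerate, and is itself the projective structure at the convex cocompact end [Be]. Its leaf is a section of the bundle, and so is transverse to the fibre. Theorem III applies. ∎

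**Proof of theorem II.** Let $U$ be the smooth part of the irreducible component of the character variety that contains $\mathcal T(G)$. After discarding a null set, we need only consider points $\rho\in U\cap\partial\mathcal T(G)$ without parabolics.

Such a $\rho$ is discrete and faithful. The manifold $N=\mathbf H^3/\rho(G)$ has a compact core with incompressible boundary components $S_1,\dots,S_k$, and each end is convex cocompact or degenerate [Bo]. Some end is degenerate, since otherwise the stability of convex cocompact groups would place $\rho$ in $\mathcal T(G)$. If $G$ is an orientable surface group, we conclude by theorem 3.1 and by theorem III applied to the identity map.

Otherwise the core is not an interval bundle. Let $N_i$ be the cover of $N$ corresponding to $S_i$. One of its ends, the *outer* one, is a copy of an end of $N$. By the covering theorem [Th, Ca], the other end is convex cocompact.

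Put $m_i=-\frac32\chi(S_i)$. Let $V_i\subset H^1(S_i,E)$ be the tangent space to the quasiconformal deformations of $N_i$ that change only the conformal structure at the inner end. It has dimension $m_i$. We claim that the restriction map
$$H^1(N,E)\longrightarrow\bigoplus_iH^1(S_i,E)/V_i\tag{6.2}$$
is injective.

Let $v$ be in the kernel. By lemma 1.2, applied to each $N_i$, the class $v$ has a bounded representative on each end of $N$. Patching these across the compact core gives a bounded representative on $N$. By lemma 1.2 again, $v$ comes from an invariant Beltrami differential $\mu$. By Sullivan's theorem [Su1], $\mu$ vanishes almost everywhere on the limit set. So $v$ is determined by the variation it induces in the conformal boundary of $N$. Each component of that boundary is the outer conformal boundary of some $N_i$, and is fixed to first order because $v|_{S_i}\in V_i$. Hence $v=0$, proving the claim.

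The Euler characteristic of the boundary of a core depends only on the abstract group [KMS, section 2]. Thus $\dim U=\sum m_i$, which is the dimension of the target of (6.2). So (6.2) maps $T_\rho U$ onto its target. In particular, if $S_i$ faces a degenerate end, the restriction map from $U$ to the character variety of $S_i$ is transverse at $\rho$.

There are only countably many homomorphisms from closed surface groups to $G$. Theorem III, applied to each of the corresponding restriction maps, completes the proof. ∎
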